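\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\begin{document}

\title{The Whitham regime of the Korteweg-de Vries\\ and nonlinear Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whitham's averaging method predicts that the slow modulations of a periodic travelling wave obey a first order quasilinear system. We prove this prediction for the cnoidal waves of the Korteweg-de Vries equation. Take any smooth, spatially periodic solution to the Whitham system that avoids the harmonic and soliton limits. The solution issued from the corresponding modulated wave stays uniformly close to the predicted wave, phase included, as long as the modulation is smooth. Neither analyticity nor smallness is required. We prove an analogous result for the kink trains of the nonlinear Klein-Gordon equation, with any periodic potential and in any dimension.

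The proofs do not use inverse scattering. We pass to hydrodynamical variables attached to the wave, and we build weighted energies in whose derivatives the singular terms cancel. The resulting bounds are uniform in the wavelength, and the convergence follows by consistency.
\end{abstract}

\section{Introduction}

The Korteweg-de Vries equation
\begin{equation}
\tag{KdV}\label{KdV}
\partial_t u - 6 u \, \partial_x u + \ep^2 \partial_x^3 u = 0
\end{equation}
models long waves in a shallow channel. It is written here in slow variables: the small number $\ep > 0$ compares the wavelength of the oscillations with the scale on which they are observed. We let $x \in \T := \R/\Z$, so that smooth data give global smooth solutions~\cite{BS}. With the notation $u_j := (\ep \partial_x)^j u$, the first three conservation laws read $\partial_t h + \partial_x f = 0$, where
\begin{align*}
h & := \big( u_0, \ \tfrac12 u_0^2, \ \tfrac12 u_1^2 + u_0^3 \big),\\
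f & := \big( u_2 - 3 u_0^2, \ u_0 u_2 - \tfrac12 u_1^2 - 2 u_0^3, \ u_1 u_3 - 6 u_0 u_1^2 - \tfrac12 (u_2 - 3 u_0^2)^2 \big).
\end{align*}
The next three conserved quantities~\cite{MGK} are the integrals of
\begin{equation}
\label{eq:higher}
H := \tfrac12 u_2^2 + 5 u_0 u_1^2 + \tfrac52 u_0^4, \qquad u_3^2 + Q_3, \qquad u_4^2 + \kappa \, u_0 u_3^2 + Q_4.
\end{equation}
Here $\kappa$ is a constant, and $Q_3$, $Q_4$ are polynomials in $(u_0, u_1, u_2)$, all independent of $\ep$.

The periodic travelling waves, or cnoidal waves, are indexed by the set $\Omega := \{ a \in \R^3 : a_1 < a_2 < a_3 \}$. For $a \in \Omega$, define $v$, $p$, $q$ and $k$ by
$$P_a(y) := 2 (y - a_1)(y - a_2)(y - a_3) = 2 y^3 + v y^2 + 2 p y + q, \qquad \frac{1}{k} := 2 \int_{a_1}^{a_2} \frac{dy}{\sqrt{P_a(y)}},$$
and set $\omega := k v$. Let $U(\theta; a)$ be the even solution, of period $1$, to
$$k^2 U_\theta^2 = P_a(U), \qquad k^2 U_{\theta\theta} = \tfrac12 P_a'(U), \qquad U(0; a) = a_1.$$
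Then $U((k x - \omega t)/\ep; a)$ solves~\eqref{KdV}. Given a function $S$ of the variables $u_j$, we write $\langle S \rangle_a$ for its mean value on this wave. It is obtained by substituting $(k \partial_\theta)^j U$ for $u_j$ and integrating over $0 \leq \theta \leq 1$.

In~\cite{Whi1}, Whitham allowed the parameter $a$ to depend on $(x, t)$ and averaged the conservation laws. Setting $w(a) := \langle h \rangle_a$ and $g(a) := \langle f \rangle_a$, this gives the system
\begin{equation}
\tag{W}\label{W}
\partial_t w(a) + \partial_x g(a) = 0.
\end{equation}
Its smooth solutions also satisfy $\partial_t k(a) + \partial_x \omega(a) = 0$ (see Appendix~\ref{sec:waves}), so that there is a phase $\Theta$ with $\partial_x \Theta = k(a)$ and $\partial_t \Theta = - \omega(a)$. The theory asserts that
\begin{equation}
\label{eq:ansatz}
u(x, t) \approx U \Big( \frac{\Theta(x, t)}{\ep}; a(x, t) \Big)
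\end{equation}
for times of order $1$, that is for about $1/\ep$ periods of the wave. This approximation is a basic tool in the study of nonlinear dispersive waves~\cite{Whi2}, but its derivations~\cite{Whi1, Luke, FFM} are formal. The problem addressed here is to prove~\eqref{eq:ansatz} for general smooth modulations.

\subsection{Main results}

We fix a solution $a \in \cC^\infty(\T \times [0, T], \Omega)$ to~\eqref{W} and a corresponding phase $\Theta$. The system is hyperbolic (see~\cite{Lev}, or Corollary~\ref{cor:sym} below), so that every smooth map from $\T$ to $\Omega$ is the initial datum of such a solution. The time $T$ is any number smaller than its lifespan. We call $\ep$ \emph{admissible} when $\ep^{-1} \int_\T k(a(x, 0)) \, dx$ is an integer, which makes the right-hand side of~\eqref{eq:ansatz} periodic in $x$.

\begin{thm}
\label{thm:conv}
For admissible $\ep$, let $u^\ep$ be the solution to~\eqref{KdV} with initial datum
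$$u^\ep(x, 0) = U \big( \Theta(x, 0)/\ep; a(x, 0) \big).$$
The following statements hold for small $\ep$, with constants that do not depend on $\ep$.

$(i)$ As $\ep \to 0$, we have
$$\max_{\T \times [0, T]} \big| u^\ep - U(\Theta/\ep; a) \big| \to 0.$$

$(ii)$ There are functions $\psi_\ep$, which tend to $0$ uniformly on $\T \times [0, T]$, such that
$$\big\| u^\ep - U(\Theta/\ep + \psi_\ep; a) \big\|_{L^2} \leq C \ep \quad \text{and} \quad \| \partial_x \psi_\ep \|_{L^2} \leq C$$
at every time $0 \leq t \leq T$.

$(iii)$ For every $\zeta \in \cC^\infty(\T, \R^3)$, the densities $h$ of $u^\ep$ satisfy
$$\max_{0 \leq t \leq T} \Big| \int_\T \zeta \cdot \big( h - w(a) \big) \, dx \Big| \leq C_\zeta \, \ep^2.$$
\end{thm}

The initial datum is the plain modulated wave, with no corrector. Note also that an error of order $\ep$ on the frequency would shift the phase by an amount of order $1$. Statement $(i)$ therefore needs the second order accuracy that appears in $(iii)$.

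Theorem~\ref{thm:conv} rests on a stability estimate, which applies to more general data. Let $\cC_a \subset \R^3$ be the closed curve described by $(U, k U_\theta, k^2 U_{\theta\theta})(\cdot \, ; a)$. Given a solution $u$ to~\eqref{KdV}, set
$$\delta(x, t) := \operatorname{dist} \big( (u_0, u_1, u_2)(x, t), \, \cC_{a(x, t)} \big).$$

\begin{thm}
\label{thm:stab}
Let $M > 0$. There is a number $C_*$, depending only on $a$, $T$ and $M$, with the following property. Assume that $0 < \ep \leq 1/C_*$, and that $u$ is a smooth solution to~\eqref{KdV} with
$$\| u_3(\cdot, 0) \|_{L^2} + \| u_4(\cdot, 0) \|_{L^2} \leq M, \qquad \| \delta(\cdot, 0) \|_{L^\infty} + \ep^{-\frac23} \| \delta(\cdot, 0) \|_{L^2} \leq \frac{1}{C_*}.$$
Then, for $0 \leq t \leq T$,
\begin{equation}
\label{eq:stab}
\| \delta(\cdot, t) \|_{L^2} \leq C_* \big( \| \delta(\cdot, 0) \|_{L^2} + \ep \big), \qquad \| \delta(\cdot, t) \|_{L^\infty} \leq C_* \ep^{-\frac12} \big( \| \delta(\cdot, 0) \|_{L^2} + \ep \big)^\frac34.
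\end{equation}
\end{thm}

The method is not restricted to integrable equations, nor to dimension one. Consider the other standard example of Whitham's theory, the nonlinear Klein-Gordon equation
\begin{equation}
\tag{KG}\label{KG}
\ep^2 (\partial_{tt} u - \Delta u) + V'(u) = 0, \qquad x \in \R^N,
\end{equation}
where $V$ is any smooth function of period $1$. The Sine-Gordon equation corresponds to $V(u) = 1 - \cos(2 \pi u)$. For each $s > 0$, there is a \emph{kink train} $W(\theta; s)$ satisfying
\begin{equation}
\label{eq:kink}
s W_{\theta\theta} = V'(W), \quad W_\theta > 0, \quad W(\theta + 1; s) = W(\theta; s) + 1, \quad \int_0^1 W_s W_\theta \, d\theta = 0.
\end{equation}
The last condition fixes how the origin of $\theta$ depends on $s$ (see Appendix~\ref{sec:waves}). With $m(s) := \int_0^1 W_\theta^2 \, d\theta$, the Whitham equation for the phase is
\begin{equation}
\label{WKG}
\partial_t \big( m(s) \partial_t \Theta \big) = \operatorname{div} \big( m(s) \nabla \Theta \big), \qquad s := |\nabla \Theta|^2 - (\partial_t \Theta)^2 > 0.
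\end{equation}
This is a quasilinear wave equation. We consider solutions of~\eqref{WKG} such that $\Theta - n \cdot x$ is $\Z^N$-periodic in $x$, for some $n \in \Z^N$, and we take $1/\ep$ to be an integer. A solution $u$ to~\eqref{KG} has \emph{finite energy} when $u - \Theta/\ep \in \cC^0([0, T], H^1(\T^N)) \cap \cC^1([0, T], L^2(\T^N))$. Since $W$ is increasing, it has a unique phase $\phi$ defined by $u = W(\phi/\ep; s)$.

\begin{thm}
\label{thm:KG}
Let $N \geq 1$, and let $\Theta$ be such a smooth solution to~\eqref{WKG} on $[0, T]$. There is a number $C_*$ such that the following statements hold for $\ep \leq 1/C_*$.

$(i)$ The phase of every finite energy solution to~\eqref{KG} satisfies
$$\max_{0 \leq t \leq T} \big\| \nabla_{x, t} (\phi - \Theta)(\cdot, t) \big\|_{L^2} \leq C_* \Big( \big\| \nabla_{x, t} (\phi - \Theta)(\cdot, 0) \big\|_{L^2} + \ep \Big).$$

$(ii)$ Let $u^\ep$ be the solution that has the same Cauchy data at $t = 0$ as $W(\Theta/\ep; s)$. Then $u^\ep - W(\Theta/\ep; s) \to 0$ in $\cC^0([0, T], L^2(\T^N))$ as $\ep \to 0$.
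\end{thm}

Statement $(i)$ carries no smallness condition. The restriction to kink trains is natural, since all the other periodic waves of the Sine-Gordon equation are spectrally unstable~\cite{JMMP}.

For conservative equations, the earlier nonlinear justifications of Whitham's theory that we know of are of three kinds. The first concerns the plane waves of nonlinear Schr\"odinger equations, treated by Grenier~\cite{Gre}, D\"ull and Schneider~\cite{DS}, and Bridges, Kostianko and Zelik~\cite{BKZ} (see also~\cite{CM}). These waves are orbits of the phase invariance, so that the Madelung transform removes the oscillations from the equation. The second relies on analyticity, as in the work of Lebeau~\cite{Leb} on semilinear wave equations. The third uses inverse scattering. Lax and Levermore~\cite{LL}, Venakides~\cite{Ven}, and Deift, Venakides and Zhou~\cite{DVZ} described in this way the oscillations that emerge in~\eqref{KdV} from data independent of $\ep$. Their analysis goes through wave breaking, but it concerns the particular modulations generated by such data.

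For general modulations of cnoidal waves, the Whitham system was validated at the spectral level in~\cite{JZ, BNR}, and for the linearized equation by Rodrigues~\cite{Rod}. Nonlinear results for anharmonic waves are known in the presence of dissipation (see e.g.~\cite{DSSS}). To our knowledge, Theorems~\ref{thm:conv} and~\ref{thm:KG} are the first ones for arbitrary smooth modulations of anharmonic waves in a Hamiltonian equation. They do not cover the limits $a_1 = a_2$ and $a_2 = a_3$, which occur at the edges of dispersive shocks. The proof of Theorem~\ref{thm:conv} also uses the quantities in~\eqref{eq:higher}, so that it does not apply to generalized Korteweg-de Vries equations.

The difficulty is that a direct estimate on the difference of the two sides of~\eqref{eq:ansatz} loses a factor $\exp(C t/\ep)$. We avoid this loss with the strategy by which de Laire and Gravejat~\cite{dLG} derived the Sine-Gordon equation from the Landau-Lifshitz equation. They write the equation in hydrodynamical variables, and use high order energies with weights that depend on the solution and cancel the dangerous terms. This gives bounds that are uniform in the small parameter, and consistency does the rest. We now explain what these variables and energies are for a cnoidal wave.

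\subsection{The hydrodynamical variables}
\label{sub:hydro}

We regard $u_0, u_1, \ldots$ as independent variables and introduce the derivations
$$D := \sum_{j \geq 0} u_{j + 1} \, \partial_{u_j}, \qquad K := \sum_{j \geq 0} D^j (6 u_0 u_1 - u_3) \, \partial_{u_j}.$$
For a function $S(x, t, u_0, u_1, \ldots)$, the notation $S_x$, $S_t$ refers to derivatives at fixed $u_j$. Along a solution to~\eqref{KdV}, we have
\begin{equation}
\label{eq:chain}
\ep \frac{d}{dx} S = D S + \ep S_x, \qquad \ep \frac{d}{dt} S = K S + \ep S_t.
\end{equation}
The words \emph{even} and \emph{odd} refer to the reflection $u_j \mapsto (-1)^j u_j$. The operators $D$ and $K$ reverse parity, while $S_x$ and $S_t$ have the parity of $S$. The functions $h$, $f$ and $H$ are even. Mean values $\langle S \rangle_b$ are taken at fixed $(x, t)$. They vanish for all $b$ when $S$ is odd, or when $S = D Z$.

Set $P := P_{a(x, t)}$, and
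$$e := u_1^2 - P(u_0), \qquad G := u_2 - \tfrac12 P'(u_0).$$
Let $\Gamma$ be the oval $\{ e = 0, \ a_1 \leq u_0 \leq a_2 \}$ in the $(u_0, u_1)$-plane. The curve $\cC_a$ is given by $(u_0, u_1) \in \Gamma$ and $G = 0$. For small $|e|$, write $P + e = P_{a^e}$, with $a^e \in \Omega$. The map
\begin{equation}
\label{eq:coord}
(\theta, e) \mapsto (u_0, u_1) = \big( U(\theta; a^e), \, k(a^e) U_\theta(\theta; a^e) \big)
\end{equation}
parametrizes the regular level curves of the function $e$ near $\Gamma$. For small $e_0 > 0$, it is thus a diffeomorphism from $\T \times [- e_0, e_0]$ onto an annulus $\cN$, and it depends smoothly on $(x, t)$. The coordinates $(\theta, e)$ replace the phase and the modulus of the Madelung transform. The angle $\theta$ is odd, and $e$ and $G$ are even. On functions of $(u_0, u_1)$, we have
\begin{equation}
\label{eq:X}
D = X + G \, \partial_{u_1}, \quad \text{with} \quad X := u_1 \partial_{u_0} + \tfrac12 P'(u_0) \partial_{u_1}, \quad X e = 0, \quad X \theta = k(a^e).
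\end{equation}

We denote by $\cA_1$ the set of smooth functions of $(x, t) \in \T \times [0, T]$ and $(u_0, u_1) \in \cN$, and by $\cA_2$ the set of polynomials in $u_2$ with coefficients in $\cA_1$. The set $\cB$ consists of the finite sums $\sum_n D^n S_n$, with $S_n \in \cA_2$. It satisfies
\begin{equation}
\label{eq:B}
\cA_2 + u_3 \cA_2 + u_4 \cA_1 \subset \cB.
\end{equation}
Indeed, if $\tilde S$ is a primitive of $S \in \cA_2$ with respect to $u_2$, then $u_3 S - D \tilde S \in \cA_2$. For $S \in \cA_1$, we have $u_4 S = D(u_3 S) - u_3 D S$.

\subsection{Sketch of the proofs of Theorems~\ref{thm:conv} and~\ref{thm:stab}}

The energy is built from the density $H$, one order above the Hamiltonian. For $a \in \Omega$, set
\begin{equation}
\label{def:c}
\begin{gathered}
\nu := \frac{\int_{a_1}^{a_2} y \sqrt{P_a(y)} \, dy}{\int_{a_1}^{a_2} \sqrt{P_a(y)} \, dy}, \qquad \ell := - \frac{p^2}{2} - \nu q,\\
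c := \big( q - p (v + 2 \nu), \ - 2 p - v (v + 2 \nu), \ - 2 (v + \nu) \big).
\end{gathered}
\end{equation}
With these weights, the energy density controls the distance to $\cC_a$ pointwise, up to a derivative.

\begin{prop}
\label{prop:coer}
If $e_0$ is small enough, there are functions $F, \alpha, \beta \in \cA_1$, with $F$ odd and $\beta > \alpha^2$, such that
$$H - c(a) \cdot h - \ell(a) + D F = \tfrac12 \big( G^2 + 2 \alpha \, G e + \beta \, e^2 \big).$$
\end{prop}

The variational description of periodic waves by higher conservation laws goes back to Lax~\cite{Lax}. Deconinck and Kapitula~\cite{DK} used $H$ to prove the orbital stability of a cnoidal wave under perturbations whose period is a fixed multiple of its own (see~\cite{GP} for a related analysis). Here the number of periods tends to infinity and the weights vary, which is why we need a pointwise statement. Averaging it symmetrizes~\eqref{W}. We set $\eta(a) := \langle H \rangle_a$, and we denote by $c'$, $w'$ and $g'$ the Jacobian matrices with respect to $a$.

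\begin{cor}
\label{cor:sym}
On $\Omega$, we have $d\ell = - w \cdot dc$, and the form $c \cdot dg$ is exact. The matrices $S_0 := (c')^T w'$ and $S_1 := (c')^T g'$ are symmetric, and $S_0$ is positive definite. The system~\eqref{W} is equivalent to $S_0 \partial_t a + S_1 \partial_x a = 0$, and to
\begin{equation}
\label{eq:adjoint}
(w')^T \partial_t c(a) + (g')^T \partial_x c(a) = 0.
\end{equation}
\end{cor}

From now on, $e_0$ is fixed, and $C$ denotes constants that depend neither on $\ep$ nor on $u$. Choose $0 < \delta_0 \leq 1$ such that $\delta \leq \delta_0$ implies
$$(u_0, u_1) \in \cN, \qquad |G| \leq 1, \qquad C^{-1} \delta \leq |e| + |G| \leq C \delta.$$
We say that a smooth solution $u$ is \emph{close to the wave} at time $t$ when $\| \delta(\cdot, t) \|_{L^\infty} \leq \delta_0$. Integrals along such a solution can be replaced by mean values, with a first order error.

\begin{lem}
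\label{lem:mean}
Let $0 < \ep \leq 1$, and assume that $u$ is close to the wave at time $t$. Let $S \in \cB$ satisfy $\langle S \rangle_{a(x, t)} = 0$ everywhere, and let $Z \in \cB$ be odd. Then, at time $t$,
$$\Big| \int_\T S \, dx \Big| \leq C \big( \| \delta \|_{L^2} + \ep \big), \qquad \Big| \int_\T D Z \, dx \Big| \leq C \ep \big( \| \delta \|_{L^2} + \ep \big).$$
\end{lem}

A Gronwall argument requires an error of second order. This is available, up to a time derivative, for functions whose mean value is stationary within the family of cnoidal waves.

\begin{prop}
\label{prop:corr}
Let $R \in \cB$ be even. Assume that $\langle R \rangle_b = O(|b - a(x, t)|^2)$ as $b \to a(x, t)$, for every $(x, t)$. Then there is a function $\chi \in \cA_1$, with $|\chi| \leq C |e|$, such that
$$\Big| \int_\T R \, dx - \ep \frac{d}{dt} \int_\T \chi \, dx \Big| \leq C \big( \| \delta \|_{L^2}^2 + \ep^2 \big),$$
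for $0 < \ep \leq 1$, on any time interval on which the solution $u$ is close to the wave. The constants are uniform when $R$ depends smoothly on a further parameter in a compact interval.
\end{prop}

The function $\chi$ is a correction of normal form type, in the spirit of the modified energy method (see e.g.~\cite{IT}). We combine these results as in the relative entropy method of Dafermos~\cite{Daf} and Yau~\cite{Yau}, with $H$ in the role of the entropy.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Take $C_* \geq 2/\delta_0$, and let $[0, T_*] \subset [0, T]$ be the largest interval on which $u$ is close to the wave. We evaluate $c$, $\ell$, $w$ and $g$ at $a(x, t)$, and set
$$E(t) := \int_\T (H - c \cdot h - \ell) \, dx.$$
The conservation laws give $E' = - \int_\T (\partial_t c \cdot h + \partial_x c \cdot f + \partial_t \ell)$. By Corollary~\ref{cor:sym}, we have $\partial_t \ell = - \partial_t c \cdot w$ and $\int_\T \partial_x c \cdot g = - \int_\T c \cdot \partial_x g = 0$. Hence,
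$$E' = - \int_\T R \, dx, \qquad R := \partial_t c \cdot (h - w) + \partial_x c \cdot (f - g).$$
The function $R$ is even, and it belongs to $\cB$ by~\eqref{eq:B}. Its mean value
$$\langle R \rangle_b = \partial_t c \cdot (w(b) - w(a)) + \partial_x c \cdot (g(b) - g(a))$$
is $O(|b - a|^2)$ because of~\eqref{eq:adjoint}. Let $\chi$ be given by Proposition~\ref{prop:corr}. By Proposition~\ref{prop:coer} and Lemma~\ref{lem:mean}, the quantity
$$\tilde E := E + \ep \int_\T \chi \, dx + C_0 \ep^2$$
is comparable to $\| \delta \|_{L^2}^2 + \ep^2$ on $[0, T_*]$, provided that the constant $C_0$ is large. Proposition~\ref{prop:corr} then gives $|\tilde E'| \leq C \tilde E$. The first inequality in~\eqref{eq:stab} follows on $[0, T_*]$, with a constant that does not depend on $C_*$.

On this interval, the functions $u_0$, $u_1$ and $u_2$ are uniformly bounded. The last two conserved quantities in~\eqref{eq:higher} therefore give $\| u_3 \|_{L^2} + \| u_4 \|_{L^2} \leq C (1 + M)$. As a result, the second derivatives in $x$ of $e$ and $G$, evaluated along $u$, are bounded by $C (1 + M) \ep^{-2}$ in $L^2$. The inequality $\| y \|_{L^\infty} \leq C (\| y \|_{L^2} + \| y \|_{L^2}^{3/4} \| y'' \|_{L^2}^{1/4})$ yields
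$$\| \delta(\cdot, t) \|_{L^\infty} \leq C_M \, \ep^{-\frac12} \big( \| \delta(\cdot, 0) \|_{L^2} + \ep \big)^\frac34 \leq C_M \big( C_*^{-1} + C_*^{-\frac13} \big)^\frac34.$$
For large $C_*$, this is less than $\delta_0/2$. Thus $T_* = T$ by continuity, and~\eqref{eq:stab} holds.
\end{proof}

The solutions $u^\ep$ of Theorem~\ref{thm:conv} satisfy $u_j = (k \partial_\theta)^j U + O(\ep)$ at $t = 0$. For small $\ep$, Theorem~\ref{thm:stab} applies and gives
\begin{equation}
\label{eq:small}
\| \delta(\cdot, t) \|_{L^2} \leq C \ep, \qquad \| \delta(\cdot, t) \|_{L^\infty} \leq C \ep^\frac14,
\end{equation}
on $[0, T]$. The angle $\theta$ is then defined along $u^\ep$. The map $\theta - \Theta/\ep$, from $\T \times [0, T]$ to $\R/\Z$, is $O(\ep)$ at $t = 0$. We let $\psi_\ep$ be its real-valued lifting with $\psi_\ep(\cdot, 0) = O(\ep)$. A duality argument shows that this phase shift is weakly small.

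\begin{prop}
\label{prop:dual}
Let $\xi \in \cC^\infty(\T, \R)$ and $\zeta \in \cC^\infty(\T, \R^3)$. For small admissible $\ep$, we have
$$\max_{0 \leq t \leq T} \Big| \int_\T \Big( \ep \, \xi \psi_\ep + \zeta \cdot \big( h - w(a) \big) \Big) dx \Big| \leq C_{\xi, \zeta} \, \ep^2.$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Statement $(iii)$ is the case $\xi = 0$ of Proposition~\ref{prop:dual}. The case $\zeta = 0$ shows that each Fourier coefficient of $\psi_\ep$ is $O(\ep)$, uniformly in time. By~\eqref{eq:chain} and~\eqref{eq:X},
$$\ep \partial_x \psi_\ep = k(a^e) - k(a) + G \, \partial_{u_1} \theta + \ep \theta_x = O(\delta + \ep),$$
so that $\| \partial_x \psi_\ep \|_{L^2} \leq C$ by~\eqref{eq:small}. The Fourier modes $|n| > n_0$ thus contribute at most $C n_0^{-1/2}$ to $\| \psi_\ep \|_{L^\infty}$. Letting $\ep \to 0$ and then $n_0 \to \infty$, we see that $\psi_\ep \to 0$ uniformly. Finally, \eqref{eq:coord} gives
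$$u^\ep = U(\Theta/\ep + \psi_\ep; a^e) = U(\Theta/\ep + \psi_\ep; a) + O(\delta).$$
Statements $(i)$ and $(ii)$ now follow from~\eqref{eq:small}.
\end{proof}

\subsection{Outline of the paper}

Section~\ref{sec:energy} contains the proofs of Proposition~\ref{prop:coer} and Corollary~\ref{cor:sym}. Lemma~\ref{lem:mean} and Propositions~\ref{prop:corr} and~\ref{prop:dual} are proved in Section~\ref{sec:deriv}. Section~\ref{sec:KG}, which can be read independently, deals with Theorem~\ref{thm:KG}. Some classical identities for the periodic waves are checked in Appendix~\ref{sec:waves}.

\section{The weighted energy of a cnoidal wave}
\label{sec:energy}

\subsection{Proof of Proposition~\ref{prop:coer}}

Expanding both sides and using~\eqref{def:c}, we obtain the polynomial identity
\begin{equation}
\label{eq:square}
H - c \cdot h - \ell = \tfrac12 G^2 - (u_0 - \nu) \big( u_1^2 + P(u_0) \big) + \tfrac12 D \big( P'(u_0) u_1 \big).
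\end{equation}
We turn the middle term into a quadratic form in $(G, e)$ by adding a derivative. All the constructions below are smooth in $(x, t)$.

\setcounter{step}{0}
\begin{step}
Removal of the terms of order zero and one.
\end{step}

At the points of $\Gamma$, write the form $\Lambda := 2 (u_0 - \nu) u_1 \, du_0$ as $\Lambda_0(\theta) \, d\theta + \Lambda_1(\theta) \, de$. The function $\Lambda_0$ is even and $\Lambda_1$ is odd. The definition of $\nu$ gives
$$\int_0^1 \Lambda_0 \, d\theta = 4 \int_{a_1}^{a_2} (y - \nu) \sqrt{P(y)} \, dy = 0.$$
Hence $F_0 := \int_0^\theta \Lambda_0 + \Lambda_1(\theta) e$ is an odd element of $\cA_1$, and $dF_0 = \Lambda$ at the points of $\Gamma$.

Let $F_* \in \cA_1$ be any odd function with this last property. On $\Gamma$, we have $\partial_{u_0} F_* = 2 (u_0 - \nu) u_1$ and $\partial_{u_1} F_* = 0$. In particular, $\partial_{u_1} F_* = \alpha e$ for an even function $\alpha \in \cA_1$. The function
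$$B := X F_* - (u_0 - \nu) \big( u_1^2 + P(u_0) \big)$$
vanishes on $\Gamma$. Since $[\partial_{u_1}, X] = \partial_{u_0}$ and $X e = 0$, we have
\begin{equation}
\label{eq:dB}
\partial_{u_1} B = \partial_{u_0} F_* + e \, X \alpha - 2 (u_0 - \nu) u_1,
\end{equation}
and this also vanishes on $\Gamma$. The field $\partial_{u_1}$ is transverse to $\Gamma$ except at the two turning points, where $u_1 = 0$. By continuity, $dB = 0$ at every point of $\Gamma$, so that $B = \beta e^2/2$ for some $\beta \in \cA_1$. In view of~\eqref{eq:X} and~\eqref{eq:square}, the identity in Proposition~\ref{prop:coer} holds for the odd function $F := F_* - P'(u_0) u_1/2$.

Differentiating~\eqref{eq:dB} with respect to $u_1$, we also find that
\begin{equation}
\label{eq:beta}
4 P \beta = 2 (\nu - u_0) - \alpha P' + 2 u_1 X \alpha \quad \text{on } \Gamma.
\end{equation}

\begin{step}
Choice of the terms of order two.
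\end{step}

Write $\nu = a_1 + \lambda (a_2 - a_1)$, and let $\gamma$ be the affine function with $\gamma(a_1) = \lambda$ and $\gamma(a_2) = 1 - \lambda$. With $Q(y) := (y - a_1)(a_2 - y)$, we have $P = 2 (a_3 - y) Q$, and
$$\nu - y - \gamma Q' + 2 \gamma' Q = 0.$$
Indeed, the left-hand side is affine and vanishes at $a_1$ and $a_2$. The function $\alpha_*(y) := \gamma(y)/(a_3 - y)$ therefore satisfies
\begin{equation}
\label{eq:alpha*}
2 (\nu - y) - \alpha_* P' + 2 P \alpha_*' = \frac{6 \gamma Q}{a_3 - y} = \frac{3 \gamma P}{(a_3 - y)^2}.
\end{equation}

Let $\alpha_0$ be the function $\alpha$ that corresponds to $F_0$. Comparing~\eqref{eq:beta} with~\eqref{eq:alpha*} shows that $\alpha_0 = \alpha_*(u_0)$ at the two turning points. These are simple zeros of $u_1$ along $\Gamma$. The restriction to $\Gamma$ of $(\alpha_*(u_0) - \alpha_0)/(4 u_1)$ is thus a smooth odd function $\Lambda_2(\theta)$. We choose
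$$F_* := F_0 + \Lambda_2(\theta) \, e^2.$$
For this choice, $\alpha = \alpha_0 + 4 u_1 \Lambda_2 = \alpha_*(u_0)$ on $\Gamma$. Since $X$ is tangent to $\Gamma$, we also have $u_1 X \alpha = P \alpha_*'$ there. Then~\eqref{eq:beta} and~\eqref{eq:alpha*} give
\begin{equation}
\label{eq:disc}
\beta - \alpha^2 = \frac{\gamma(u_0) \big( 3 - 4 \gamma(u_0) \big)}{4 (a_3 - u_0)^2} \quad \text{on } \Gamma.
\end{equation}

\begin{step}
Positivity.
\end{step}

The number $\lambda$ is the mean of the probability density on $(0, 1)$ proportional to $\sqrt{y (1 - y)(y_* - y)}$, where $y_* := (a_3 - a_1)/(a_2 - a_1) > 1$. The ratio of this density to $\sqrt{y (1 - y)}$ is decreasing, and its ratio to $\sqrt{y} \, (1 - y)$ is increasing. These two comparison densities have means $1/2$ and $3/7$. Hence $3/7 \leq \lambda \leq 1/2$, and $\gamma$ takes its values in $[3/7, 4/7]$ on $[a_1, a_2]$. The right-hand side of~\eqref{eq:disc} is therefore positive. By compactness, $\beta > \alpha^2$ on $\cN$ when $e_0$ is small. \qed

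\subsection{Proof of Corollary~\ref{cor:sym}}

We apply Proposition~\ref{prop:coer} with a constant $a \in \Omega$. On the cnoidal wave with parameter $b$ close to $a$, we have
\begin{equation}
\label{eq:onb}
e = (P_b - P_a)(u_0), \qquad G = \tfrac12 (P_b - P_a)'(u_0).
\end{equation}
The map $b \mapsto P_b - P_a$ is a local diffeomorphism onto a neighbourhood of $0$ in the polynomials of degree at most two. Hence $\langle e^2 + G^2 \rangle_b$ is comparable to $|b - a|^2$. By Proposition~\ref{prop:coer}, so is $\eta(b) - c(a) \cdot w(b) - \ell(a)$. Its value and its differential vanish at $b = a$, which means that
$$\ell = \eta - c \cdot w, \qquad d\eta = c \cdot dw.$$
This gives $d\ell = - w \cdot dc$. Its Hessian at $b = a$ is positive definite, with entries $\partial_{ij} \eta - c \cdot \partial_{ij} w = \partial_i c \cdot \partial_j w$. This Hessian is the matrix $S_0$.

By~\eqref{eq:flux} below, we have $g = v w + g^0$, with $g^0 := (p, - q/2, (v q - p^2)/2)$. Using~\eqref{def:c}, we compute
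$$c \cdot dg^0 - \ell \, dv = d \big( p q + \tfrac12 p^2 v - \tfrac12 v^2 q \big),$$
the terms containing $\nu$ cancelling out. Thus $c \cdot dg = d(v \eta) + c \cdot dg^0 - \ell \, dv$ is exact, and $S_1$ is symmetric.

Finally, multiplying~\eqref{W} by the invertible matrix $(c')^T$ gives $S_0 \partial_t a + S_1 \partial_x a = 0$. Replacing $S_0$ and $S_1$ by their transposes gives~\eqref{eq:adjoint}. \qed

\section{The derivation of the Whitham system}
\label{sec:deriv}

In this section, functions of $\theta$ may also depend on $(x, t)$. When they are periodic, we regard them as elements of $\cA_1$ through~\eqref{eq:coord}. A dot stands for the derivative $k(a) \partial_\theta$. By~\eqref{eq:X}, it coincides with $D$ on the curve $\cC_a = \{ e = G = 0 \}$.

\subsection{Proof of Lemma~\ref{lem:mean}}

Integrating the first identity in~\eqref{eq:chain} gives
\begin{equation}
\label{eq:ipp}
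\int_\T D Z \, dx = - \ep \int_\T Z_x \, dx,
\end{equation}
for all $Z \in \cB$. The elements of $\cA_2$ are bounded along $u$. Iterating~\eqref{eq:ipp}, we see that the terms $D^n S_n$ with $n \geq 1$ in the decomposition of $S$ contribute $O(\ep)$ to its integral. Their mean values vanish, so that we can assume that $S \in \cA_2$.

The restriction of $S$ to $\cC_a$ has mean zero. It is therefore equal to $\dot Y$ for a periodic function $Y(\theta)$. The function $S - D Y \in \cA_2$ vanishes on $\cC_a$, so that it is $O(\delta)$, while the integral of $D Y$ is $O(\ep)$. This proves the first estimate. The second follows from~\eqref{eq:ipp} and the first one, because $Z_x$ is odd. \qed

\subsection{Proof of Proposition~\ref{prop:corr}}

For even functions $R_1, R_2 \in \cB$, we write $R_1 \equiv R_2$ when
$$R_1 - R_2 = D Z + S,$$
where $Z \in \cB$ is odd and $S \in \cA_2$ vanishes to second order on $\cC_a$. In this case, Lemma~\ref{lem:mean} and~\eqref{eq:onb} give
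\begin{equation}
\label{eq:equiv}
\Big| \int_\T (R_1 - R_2) \, dx \Big| \leq C \big( \| \delta \|_{L^2}^2 + \ep^2 \big), \qquad \langle R_1 - R_2 \rangle_b = O(|b - a|^2).
\end{equation}
We shall find an odd function $\chi$ such that $R \equiv K \chi$.

\setcounter{step}{0}
\begin{step}
We have $R \equiv r(\theta) G$, where $r$ is even and $\int_0^1 r \, d\theta = \int_0^1 r U \, d\theta = 0$.
\end{step}

Taking the even part of a decomposition $R = \sum D^n S_n$, we can assume that $R \in \cA_2$. The restriction of $R$ to $\cC_a$ is even and has mean zero. It is equal to $\dot Y_0$ for an odd periodic function $Y_0$. The Taylor formula for $R - D Y_0$ gives
$$R \equiv r_1(\theta) e + r_2(\theta) G,$$
with $r_1$ and $r_2$ even. Write $r_1 = \bar r + \dot Y_1$, where $\bar r$ does not depend on $\theta$, and $Y_1$ is odd and periodic. Since $D e = 2 u_1 G$, we have $0 \equiv D(Y_1 e) \equiv \dot Y_1 e + 2 Y_1 \dot U G$. Hence
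$$R \equiv \bar r e + r(\theta) G, \qquad r := r_2 - 2 Y_1 \dot U.$$
We now differentiate the mean value of this function at $b = a$. By~\eqref{eq:onb}, \eqref{eq:equiv} and the assumption on $R$,
$$\bar r \int_0^1 Q(U) \, d\theta + \frac12 \int_0^1 r \, Q'(U) \, d\theta = 0,$$
for every polynomial $Q$ of degree at most two. The choices $Q = 1$, $Q = y$ and $Q = y^2$ show in turn that $\bar r = 0$, $\int_0^1 r = 0$ and $\int_0^1 r U = 0$.

\begin{step}
Construction of $\chi$.
\end{step}

Let $Y_2$ be the odd periodic function with $\dot Y_2 = r$. The function $Y_2 \dot U$ is even, and its mean value is $- \int_0^1 r U = 0$. It is therefore equal to $\dot Y_3$ for an odd periodic function $Y_3$. Odd periodic functions vanish at $\theta = 0$ and $\theta = 1/2$. These points are the zeros of $\dot U$, and they are simple. Since $\dot Y_3 = Y_2 \dot U$, the function $Y_3$ vanishes there to third order. We can then define the smooth odd functions
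$$\mu := - \frac{Y_3}{2 \dot U^2}, \qquad \chi := \mu(\theta) \, e.$$
On $\cC_a$, we have $\partial_{u_0} \chi = - 2 \mu \ddot U$ and $\partial_{u_1} \chi = 2 \mu \dot U$. On this curve, the function $J := \partial_{u_0} \chi - D \partial_{u_1} \chi$ is thus equal to
$$- 4 \mu \ddot U - 2 \dot \mu \dot U = \frac{\dot Y_3}{\dot U} = Y_2.$$
Since $J$ is odd and affine in $u_2$, we can write $J = Y_2(\theta) + J_1 e + J_2 G$, with $J_1, J_2 \in \cA_1$ odd.

\begin{step}
Conclusion.
\end{step}

The identity $D G = u_3 - (6 u_0 + v) u_1$ means that $(K + v D) u_j = - D^{j + 1} G$. Therefore,
$$K \chi + D(v \chi) = - \partial_{u_0} \chi \, D G - \partial_{u_1} \chi \, D^2 G = - D \big( \partial_{u_1} \chi \, D G \big) - J \, D G.$$
Moreover,
$$- J \, D G = - D \big( (Y_2 + J_1 e) G + \tfrac12 J_2 G^2 \big) + G \, D (Y_2 + J_1 e) + \tfrac12 G^2 D J_2.$$
The functions $v \chi$, $\partial_{u_1} \chi \, D G$ and $(Y_2 + J_1 e) G + J_2 G^2/2$ are odd, and they belong to $\cB$ by~\eqref{eq:B}. The function $D(Y_2 + J_1 e) \in \cA_2$ is equal to $r$ on $\cC_a$. Hence $K \chi \equiv r G \equiv R$.

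By~\eqref{eq:chain}, we have
$$\int_\T K \chi \, dx = \ep \frac{d}{dt} \int_\T \chi \, dx - \ep \int_\T \chi_t \, dx.$$
Since $\chi_t$ is odd, Lemma~\ref{lem:mean} bounds the last term by $C \ep (\| \delta \|_{L^2} + \ep)$. Together with~\eqref{eq:equiv}, this proves the estimate. Each operation above preserves smooth dependence on a parameter, which gives the uniformity of the constants. \qed

\subsection{Proof of Proposition~\ref{prop:dual}}

Fix $\tau \in [0, T]$. Let $\varphi : \T \times [0, T] \to \R^3$ solve
\begin{equation}
\label{eq:phi}
(w')^T \partial_t \varphi + (g')^T \partial_x \varphi = \xi \, \nabla_a \omega, \qquad \varphi(\cdot, \tau) = \zeta,
\end{equation}
where the coefficients are evaluated at $a(x, t)$. For the unknown $(c')^{-1} \varphi$, this is a linear symmetric hyperbolic system with principal part $S_0 \partial_t + S_1 \partial_x$. It has a unique solution, which is smooth in $(x, t, \tau)$.

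Set $I(t) := \int_\T ( \ep \xi \psi_\ep + \varphi \cdot (h - w) ) \, dx$. Using~\eqref{eq:chain}, the conservation laws and~\eqref{W}, we obtain
$$I' = \int_\T R \, dx + \ep \int_\T \xi \theta_t \, dx, \qquad R := \xi (K \theta + \omega) + \partial_t \varphi \cdot (h - w) + \partial_x \varphi \cdot (f - g).$$
The partial derivatives of $\theta$ belong to $\cA_1$, and $\theta_t$ is odd. By Lemma~\ref{lem:mean} and~\eqref{eq:small}, the second term in $I'$ is $O(\ep^2)$.

The function $R$ is even and belongs to $\cB$ by~\eqref{eq:B}. On the wave with parameter $b$, we have $K \theta = - v(b) D \theta$, and $\theta$ increases by $1$ over a period. Hence $\langle K \theta \rangle_b = - \omega(b)$, and
$$\langle R \rangle_b = - \xi \big( \omega(b) - \omega(a) \big) + \partial_t \varphi \cdot \big( w(b) - w(a) \big) + \partial_x \varphi \cdot \big( g(b) - g(a) \big).$$
This is $O(|b - a|^2)$ by~\eqref{eq:phi}. Proposition~\ref{prop:corr} and~\eqref{eq:small} now give $I(\tau) = I(0) + O(\ep^2)$, uniformly in $\tau$.

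At $t = 0$, we have $\psi_\ep = O(\ep)$, $u_0 = U$ and $u_1 = k U_\theta + \ep \, \partial_x a \cdot \nabla_a U$. Therefore,
$$h - w = h^0(x, \Theta/\ep) + \ep h^1(x, \Theta/\ep) + O(\ep^2), \qquad h^1 = \big( 0, 0, k U_\theta \, \partial_x a \cdot \nabla_a U \big).$$
The function $h^0$ has mean zero in $\theta$ by the definition of $w$, and so does the odd function $h^1$. Since $\partial_x \Theta = k > 0$, two integrations by parts show that $\int_\T \varphi \cdot (h - w) = O(\ep^2)$ at $t = 0$. Thus $I(\tau) = O(\ep^2)$, as claimed. \qed

\section{The derivation of the Whitham equation for kink trains}
\label{sec:KG}

In this section, the indices $i, j$ run from $0$ to $N$, with $\partial_0 = \partial_t$. They are raised with the metric $\eta^{ij} := \operatorname{diag}(-1, 1, \ldots, 1)$, and repeated indices are summed. We set $k_i := \partial_i \Theta$, so that $s = k^i k_i$. Equations~\eqref{KG} and~\eqref{WKG} become $\ep^2 \partial^i \partial_i u = V'(u)$ and $\partial_i (m k^i) = 0$. We write $W$ for $W(\theta; s(x, t))$, and $\langle \cdot \rangle$ for the mean value in $\theta$. The operators $\cD_i := k_i \partial_\theta + \ep \partial_i$, which act on functions of $(x, t, \theta)$, commute with each other and with $\partial_\theta$.

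\subsection{The corrected profile}

We need one term of the two-scale expansion of Luke~\cite{Luke}.

\begin{lem}
\label{lem:profile}
There is a smooth function $z(x, t, \theta)$, periodic in $x$ and $\theta$, such that $\cU := W + \ep z W_\theta$ satisfies
$$\cD^i \cD_i \cU - V'(\cU) = \ep^2 r, \qquad r = r_0 + O(\ep).$$
Here $r_0$ is smooth, periodic and independent of $\ep$. Moreover, $\langle W_\theta^2 z_\theta \rangle = \langle W_\theta r_0 \rangle = 0$.
\end{lem}

\begin{proof}
Set $L := s \partial_\theta^2 - V''(W)$ and $W_1 := z W_\theta$. The terms of order $\ep$ cancel when
\begin{equation}
\label{eq:W1}
L W_1 = - 2 k^i \partial_i W_\theta - (\partial_i k^i) W_\theta.
\end{equation}
Since $L W_\theta = 0$, multiplication by $W_\theta$ turns this equation into $s (W_\theta^2 z_\theta)_\theta = - \partial_i (k^i W_\theta^2)$. The right-hand side has mean zero by~\eqref{WKG}. We integrate once, choose the constant so that $\langle z_\theta \rangle = 0$, and integrate again.

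Differentiating the profile equation with respect to $s$ gives $L W_s = - W_{\theta\theta}$. By~\eqref{eq:W1} and the last condition in~\eqref{eq:kink},
$$\tfrac12 \langle W_\theta^2 z_\theta \rangle = \langle W_\theta \, \partial_\theta W_1 \rangle = \langle W_s \, L W_1 \rangle = - 2 k^i \partial_i s \, \langle W_s W_{s\theta} \rangle - (\partial_i k^i) \langle W_s W_\theta \rangle = 0.$$
Finally, we multiply the equation for $\cU$ by $\cU_\theta$ and average. This yields
$$\ep^2 \langle \cU_\theta r \rangle = \ep \, \partial_i \langle \cU_\theta \cD^i \cU \rangle = \ep \, \partial_i \Big( m k^i + 2 \ep k^i \langle W_\theta \, \partial_\theta W_1 \rangle + \ep \, \partial^i s \, \langle W_\theta W_s \rangle \Big) + O(\ep^3).$$
The right-hand side is $O(\ep^3)$, so that $\langle W_\theta r_0 \rangle = 0$.
\end{proof}

\subsection{Proof of statement $(i)$ in Theorem~\ref{thm:KG}}

For small $\ep$, the derivative $\cU_\theta$ is bounded from above and below by positive constants. We can then define the hydrodynamical variables $\psi$ and $\Pi$ by
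$$u = \cU(x, t, \Theta/\ep + \psi), \qquad \Pi_i := \cU_\theta \, \partial_i \psi = \partial_i u - \ep^{-1} \cD_i \cU.$$
Here and below, functions of $\theta$ are evaluated at $\Theta/\ep + \psi$. The phase translates of the modulated wave act as an approximate field of extremals, in the sense of Weierstrass (compare with~\cite{Mos}).

Since $V'$ is Lipschitz, the flow of~\eqref{KG} is global and continuous at the level $H^1 \times L^2$, and it preserves the regularity $H^2 \times H^1$. By density, we can assume that $u$ has this regularity. The chain rule gives
$$\partial_j \Pi_i = \partial_i \partial_j u - \ep^{-2} \cD_i \cD_j \cU - \gamma_i \Pi_j, \qquad \gamma_i := \frac{\cD_i \cU_\theta}{\ep \, \cU_\theta} = \frac{k_i}{\ep} \frac{\cU_{\theta\theta}}{\cU_\theta} + O(1).$$
Taking the trace and the antisymmetric part, we obtain
$$\partial_i \Pi^i = - r - \gamma_i \Pi^i, \qquad \partial_i \Pi_j - \partial_j \Pi_i = \gamma_i \Pi_j - \gamma_j \Pi_i.$$
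Set $\Sigma^i_j := \Pi^i \Pi_j - \frac12 \delta^i_j \, \Pi^l \Pi_l$ and $\mathcal{Q} := (\cU_{\theta\theta}/\cU_\theta) \, \Pi^l \Pi_l$. The two previous equations imply
\begin{align}
\label{eq:current}
\partial_i (\cU_\theta \Pi^i) & = \mathcal{Q} - \cU_\theta r,\\
\label{eq:stress}
\partial_i \Sigma^i_j & = - \gamma_j \Pi^l \Pi_l - r \Pi_j = - \ep^{-1} k_j \mathcal{Q} + O \big( |\Pi| + |\Pi|^2 \big).
\end{align}

The only singular term in~\eqref{eq:stress} is parallel to $k_j$. We remove it by measuring the energy in the frame of the kinks, as Jerrard~\cite{Jer} does for a single interface. Set
$$Z := (1, \mathbf{v}), \qquad \mathbf{v} := - \frac{\partial_t \Theta}{|\nabla \Theta|^2} \nabla \Theta.$$
Then $Z^j k_j = 0$, and $\max |\mathbf{v}| < 1$ because $s > 0$. The weighted energy
$$\mathfrak{E} := - \int_{\T^N} \Sigma^0_j Z^j = \frac12 \int_{\T^N} \cU_\theta^2 \Big( (\partial_t \psi)^2 + |\nabla \psi|^2 + 2 \partial_t \psi \, \mathbf{v} \cdot \nabla \psi \Big)$$
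is therefore comparable to $\| \nabla_{x, t} \psi \|_{L^2}^2$. By~\eqref{eq:stress}, it satisfies $|\mathfrak{E}'| \leq C (1 + \mathfrak{E})$. Hence,
\begin{equation}
\label{eq:psi-bound}
\max_{0 \leq t \leq T} \| \nabla_{x, t} \psi(\cdot, t) \|_{L^2} \leq C \big( 1 + \| \nabla_{x, t} \psi(\cdot, 0) \|_{L^2} \big).
\end{equation}

To return to $\phi$, write $\cU = W(\Xi; s)$. The function $\Xi(x, t, \theta)$ is equal to $\theta + \ep z + O(\ep^2)$ in $\cC^1$, and $\phi = \ep \, \Xi(x, t, \Theta/\ep + \psi)$. Thus,
\begin{equation}
\label{eq:phi-psi}
\partial_i (\phi - \Theta) = \ep \, \Xi_\theta \, \partial_i \psi + \ep k_i z_\theta + O(\ep^2).
\end{equation}
Statement $(i)$ follows from~\eqref{eq:psi-bound} and~\eqref{eq:phi-psi}. \qed

\subsection{Proof of statement $(ii)$ in Theorem~\ref{thm:KG}}

At $t = 0$, the function $\phi - \Theta$ and its first derivatives vanish. By~\eqref{eq:phi-psi},
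\begin{equation}
\label{eq:init}
\psi = O(\ep), \qquad \partial_i \psi = - k_i z_\theta + O(\ep) \qquad \text{at } t = 0.
\end{equation}
In view of~\eqref{eq:psi-bound}, $\psi$ is bounded in $L^\infty(H^1) \cap W^{1, \infty}(L^2)$. Along a subsequence, it converges in $\cC^0([0, T], L^2)$, and weakly in $H^1(\T^N \times (0, T))$, to a function $\psi_*$ with $\psi_*(\cdot, 0) = 0$. Since $|u^\ep - W(\Theta/\ep; s)| \leq C (|\psi| + \ep)$, it suffices to prove that $\psi_* = 0$. We identify its equation by the argument used for laminates in homogenization~\cite{Tar}.

\setcounter{step}{0}
\begin{step}
With $m_* := \langle W_\theta^{-2} \rangle^{-1}$, we have, weakly in $L^2(\T^N \times (0, T))$,
$$\cU_\theta \Pi^i \rightharpoonup A^{ij} \partial_j \psi_*, \qquad A^{ij} := m \, \eta^{ij} + (m_* - m) \frac{k^i k^j}{s}.$$
\end{step}

Let $b(x, t, \theta)$ be smooth and periodic, with mean zero, and let $B$ be its primitive in $\theta$ with mean zero. Square brackets indicate that a function is evaluated at $\Theta/\ep + \psi$ before it is differentiated. We have
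$$|\nabla \Theta|^2 b = \ep \nabla \Theta \cdot \nabla [B] + O \big( \ep (1 + |\nabla \psi|) \big).$$
Hence $b \rightharpoonup 0$ at each time, and also in space-time. The same holds for $B$ and its partial derivatives. If $Y$ is a smooth vector field with $Y \Theta = 0$, it follows that
\begin{equation}
\label{eq:tangent}
b \, Y \psi = Y [B] - Y B \rightharpoonup 0.
\end{equation}
Next, \eqref{eq:current} gives
\begin{equation}
\label{eq:normal}
b \, \cU_\theta^2 \, k^j \partial_j \psi = \ep \, \partial_i \big[ B \, \cU_\theta \Pi^i \big] + O \big( \ep (1 + |\Pi|^2) \big) \rightharpoonup 0.
\end{equation}
These limits hold in the sense of distributions, and weakly in $L^2$ because the left-hand sides are bounded there.

We use~\eqref{eq:tangent} with $b = W_\theta^2 - m$, and~\eqref{eq:normal} with $b = W_\theta^{-2} - 1/m_*$. Since $\cU_\theta = W_\theta + O(\ep)$, this gives
$$\cU_\theta^2 \, Y \psi \rightharpoonup m \, Y \psi_*, \qquad \cU_\theta^2 \, k^j \partial_j \psi \rightharpoonup m_* k^j \partial_j \psi_*.$$
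The claim follows by taking $Y = \partial^i - s^{-1} k^i k^j \partial_j$.

\begin{step}
The function $\psi_*$ vanishes.
\end{step}

Let $\varphi \in \cC^\infty(\T^N \times [0, T])$ vanish at $t = T$. We multiply~\eqref{eq:stress} by $\ep \varphi k^j/s$ and integrate by parts. Since $\Sigma$ is bounded in $L^\infty(L^1)$, we obtain $\iint \varphi \mathcal{Q} = O(\ep)$. By Lemma~\ref{lem:profile}, we have $\cU_\theta r \rightharpoonup 0$. The same lemma and~\eqref{eq:init} give
$$\cU_\theta \Pi_0 = - k_0 W_\theta^2 z_\theta + O(\ep) \rightharpoonup 0 \quad \text{at } t = 0.$$
Testing~\eqref{eq:current} against $\varphi$ and passing to the limit, we conclude that
\begin{equation}
\label{eq:limit}
\int_0^T \int_{\T^N} A^{ij} \partial_j \psi_* \, \partial_i \varphi = 0.
\end{equation}

The form $A$ is equal to $m_* \eta$ along the spacelike direction $k$, and to $m \eta$ on its orthogonal complement. It is therefore Lorentzian. Moreover, $m_* \leq m$ by the Cauchy-Schwarz inequality, so that $A^{00} \leq - m < 0$. The operator $\partial_j (A^{ij} \partial_i \, \cdot)$ is thus strictly hyperbolic with respect to $t$. Given a smooth function $\xi$, we can solve $\partial_j (A^{ij} \partial_i \varphi) = \xi$ with zero Cauchy data at $t = T$. Since $\psi_*(\cdot, 0) = 0$, an integration by parts in~\eqref{eq:limit} gives $\iint \xi \psi_* = 0$. Hence $\psi_* = 0$. \qed

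\appendix
\section{Properties of the periodic waves}
\label{sec:waves}

The computations of this appendix are classical~\cite{Whi1, Whi2}. We include them in our normalization.

On a cnoidal wave, we have $u_1^2 = P_a(u_0)$, $u_2 = 3 u_0^2 + v u_0 + p$ and $u_3 = (6 u_0 + v) u_1$. Substituting these expressions into $f$ and averaging gives
\begin{equation}
\label{eq:flux}
g = v w + \big( p, \ - \tfrac12 q, \ \tfrac12 (v q - p^2) \big).
\end{equation}
The action $\mathcal{I} := 2 \int_{a_1}^{a_2} \sqrt{P_a}$ satisfies
$$k \mathcal{I} = \tfrac12 \langle u_1^2 + P_a(u_0) \rangle_a = p w_1 + v w_2 + w_3 + \tfrac12 q, \qquad k \, d\mathcal{I} = w_1 \, dp + w_2 \, dv + \tfrac12 \, dq.$$
It follows that $\mathcal{I} \, dk = (p, v, 1) \cdot dw$, and then, by~\eqref{eq:flux}, that $\mathcal{I} \, d\omega = (p, v, 1) \cdot dg$. The scalar product of~\eqref{W} with $(p, v, 1)$ is therefore the equation $\mathcal{I} \, (\partial_t k + \partial_x \omega) = 0$.

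The increasing solutions to the profile equation in~\eqref{eq:kink} that we need are given by $s W_\theta^2 = 2 (E + V(W))$, with $E > - \min V$. The condition $W(\theta + 1) = W(\theta) + 1$ reads
\begin{equation}
\label{eq:period}
\int_0^1 \frac{dy}{\sqrt{2 (E + V(y))}} = \frac{1}{\sqrt{s}}.
\end{equation}
The integral decreases from $+ \infty$ to $0$, with a negative derivative in $E$. Hence~\eqref{eq:period} defines a smooth function $E(s)$, and a smooth family of profiles. A translation of $\theta$ by $\theta_0(s)$ adds $m \theta_0'$ to $\langle W_s W_\theta \rangle$, so that the last condition in~\eqref{eq:kink} can be met.

Finally, differentiating $\sqrt{s} \, m = \int_0^1 \sqrt{2 (E + V)}$ gives $m + 2 s m' = 2 E'$, and differentiating~\eqref{eq:period} gives $2 E' = m_*$. The coefficients $m \eta^{ij} + 2 m' k^i k^j$ of~\eqref{WKG} are thus the numbers $A^{ij}$ of Section~\ref{sec:KG}. This equation is strictly hyperbolic, and it has a local smooth solution for all smooth periodic data $\nabla_{x, t} \Theta(\cdot, 0)$ with $s > 0$.

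\end{document}
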